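# Convex Semialgebraic Problems of Bounded Degree Beat the Hölder Rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** On convex functions with $\nu$-Hölder subgradients, the optimal dimension-free error after $K$ first-order oracle calls is of order $K^{-(1+3\nu)/2}$. We prove that on semialgebraic functions of any fixed degree it is $K^{-(1+\nu)+o(1)}$, for every $\nu\in[0,1]$. In particular, nonsmooth problems of bounded degree need $\varepsilon^{-1-o(1)}$ calls instead of $\varepsilon^{-2}$. One randomized black-box method attains these rates on composite problems without being given the degree, the Hölder data, the distance to a solution or a target accuracy. The exponent $1+\nu$ is optimal already in degree two. The main tool is a finite smoothing theorem: averaging over a number of adaptively chosen directions that does not depend on the dimension removes all the nonsmoothness an accelerated method can encounter. The results concern oracle complexity in exact arithmetic.

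## 1 Introduction

The subject of this paper is the oracle complexity of

$$\operatorname*{minimize}_{x\in\mathbb R^n}\ \varphi(x):=f(x)+g(x).\tag{P}$$

Here $g$ is a known closed convex function. The function $f$ is convex and semialgebraic, and it is seen only through its values and subgradients.

Oikonomidis et al. (2024) proved that adaptive proximal gradient methods in the style of Malitsky and Mishchenko (2020) converge at the rate $O(K^{-\nu})$ when $\nabla f$ is locally Hölder of order $\nu>0$. They highlight the $C^1$ semialgebraic functions, which always satisfy this assumption. They leave open whether their rate can be improved and whether $\nu=0$ can be covered. Behind both lies a question that does not depend on the algorithm: how fast can a convex semialgebraic function be minimized?

If only Hölder continuity is used, the answer is $K^{-(1+3\nu)/2}$ (Nemirovski and Yudin, 1983). Universal methods attain this rate (Nesterov, 2015; Li and Lan, 2023), and randomization does not improve the exponent (Diakonikolas and Guzmán, 2020). However, the hard instances are built from maxima of about $K$ affine functions, so their algebraic complexity grows with the budget.

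Faster rates are known under other forms of structure. Smoothing gives $O(1/K)$ when a suitable representation of $f$ is supplied (Nesterov, 2005). It gives $O(K^{-p})$ for $\ell_p$ regression with access to the data matrix (Xin and Deng, 2026). Isotropic randomized smoothing needs no representation, but its bounds depend on $n$ (Duchi et al., 2012). In the black-box model, Han and Lewis (2023) and Davis and Jiang (2024) obtain fast local convergence near regular minimizers. The closest global result is that of Zhang and Sra (2025), who obtain $O(1/K)$ for functions with finitely many unknown smooth pieces. Their constant involves the curvature of the pieces, which is already unbounded for $\|Ax-b\|$.

### Our contribution

- **The optimal exponent.** For every fixed degree, we show that the dimension-free error after $K$ calls is $K^{-(1+\nu)+o(1)}$ (Theorems 3.3 and 3.5). This improves on the general Hölder rate for every $\nu<1$. No growth condition or curvature bound is assumed.
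- **Universality.** A single anytime method attains this rate for all degrees and all $\nu\in[0,1]$, under only local Hölder continuity (Corollary 3.4).
- **Finite smoothing.** Suppose that, whenever large curvature is found, the function is averaged along the direction found and toward the point where it was found. We prove that this can happen only a bounded number of times (Theorem 2.2). The proof rests on an approximate version of the polynomial method.

## 2 Semialgebraic, black-box, dimension-free

A continuous function $f$ has *degree at most $D$* if there is a nonzero real polynomial $Q$ of total degree at most $D$ such that

$$Q(x,f(x))=0\qquad\text{for all }x.$$

Every continuous semialgebraic function has finite degree.

**Assumption 2.1.** The following hold for (P) and a starting point $\bar x$.

- **A1.** $f:\mathbb R^n\to\mathbb R$ is convex and has degree at most $D$.
- **A2.** $g$ is proper, lsc and convex, and $\bar x\in\operatorname{dom}g$.
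- **A3.** The ball $B(\bar x,R)$ contains a minimizer of $\varphi$.
- **A4.** $\|\xi-\xi'\|\le L\|x-x'\|^\nu$ for all $x,x'\in B(\bar x,4R)$, $\xi\in\partial f(x)$ and $\xi'\in\partial f(x')$. Here $\nu\in[0,1]$ and $0^0=1$.

An oracle call at $x$ returns $f(x)$ and some subgradient $\nabla f(x)$. The polynomial $Q$ is never given. As usual in information-based complexity, only calls are counted. All other computations, including those with $g$, are exact and free.

Fix $D$ and $\delta\in(0,1]$. For an integer $N$ put $\Lambda:=N^{\delta/5}$. The symbols $\lesssim$ and $O(\cdot)$, and the phrase "$N$ large", involve only $D$ and $\delta$.

Most of the analysis takes place in the following *normalized setting*, to which Theorem 3.3 will be reduced. We assume A1, that $g$ is proper, lsc and convex, and that

$$
\begin{gathered}
\operatorname{dom}g\subseteq B(0,N),\qquad f(0)=0,\qquad 0\in\partial f(0),\\
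\|\xi-\xi'\|\le1\quad\text{for subgradients at points of }B(0,2N)\text{ at distance}\le1.
\end{gathered}\tag{1}
$$

On $B(0,2N)$ the function $f$ is then $2N$-Lipschitz and $0\le f\le4N^2$. If $\|d\|\le1$ and $y\pm d$ lie in this ball, then

$$0\le f(y+d)+f(y-d)-2f(y)\le2\|d\|.\tag{2}$$

The subgradient method needs order $N^2$ steps to reach constant accuracy on a $1$-Lipschitz function over $B(0,N)$. Our aim is $N^{1+\delta}$ calls.

### 2.1 Smoothness estimates

Let $M$ be an integer, $c:=1/(48M)$ and $z\in B(0,N)$. A *probe* of length $k\le M$ is a list of triples $(x_i,y_i,v_i)_{i\le k}$ with

$$\|x_i\|\le N,\qquad\|y_i-x_i\|\le1,\qquad\|v_i\|=1.$$

Let $W_k$ be the $n\times3k$ matrix whose $i$th block of columns is $(x_i-z,\ y_i-x_i,\ v_i)$. With $\theta$ uniform on $\Theta_k:=[-c,c]^{3k}$, define

$$F_k(x):=\mathbb E f(x+W_k\theta),\qquad \mathcal D_k(y,d):=F_k(y+d)+F_k(y-d)-2F_k(y).$$

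Thus $F_0=f$ and $\|W_k\theta\|\le N/12$. We drop the index $k$ when the probe is fixed.

**Theorem 2.2 (finite smoothing).** *There is $M=M(D,\delta)$ such that, in the normalized setting with $N$ large, no probe of length $M$ admits numbers $s_j\in[N^{-2},1]$ with*

$$\mathcal D_{j-1}(y_j,s_jv_j)>\Lambda s_j^2\qquad(j=1,\dots,M).\tag{3}$$

From now on $M$ is this constant. The columns $x_i-z$ may have length of order $N$. Averaging along them is nevertheless cheap if the points involved are nearly optimal.

**Lemma 2.3 (cost of smoothing).** *Suppose that $\varphi\le\min\varphi+2$ at $z,x_1,\dots,x_k$. Put $\Phi:=F+g$ and*

$$x^\sharp:=x+\tfrac1{24}(z-x)+c\sum_{i\le k}(x_i-z).$$

*Then $\Phi\ge\varphi$, and $\Phi(x^\sharp)\le\varphi(x)+\frac18$ for every $x\in\operatorname{dom}g$.*

The variation of the subgradients over the averaging box is controlled by the weight

$$w(\theta):=\prod_{i\le3k}\Big(1-\big(1-\tfrac1N\big)\tfrac{|\theta_i|}{c}\Big)^{-1},$$

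which satisfies $w\ge1$ and $\mathbb Ew\le(2\ln N)^{3M}$.

**Lemma 2.4 (subgradient envelope).** *Let $\|x\|\le N$, $F(x)-f(x)\le2$ and $\|y-x\|\le\frac12$. Then every subgradient of $f$ at $y+W\theta$ lies within $4w(\theta)$ of $\nabla f(x)$.*

## 3 The probing method

We run an accelerated method (Auslender and Teboulle, 2006) on $F+g$ and extend the probe whenever large curvature is met. Sampling cannot estimate $\nabla F$ accurately enough with few calls. Instead, the method keeps a *memory* of small balls on which $f$ is analytic, and continues these pieces of the graph algebraically. It uses the following four operations.

**Charts.** A chart at $x$ consists of three objects:

- a random center $x'$ within $\eta/(2N)$ of $x$, where $\eta:=N^{-6}$;
- a prediction $\tilde f_x(\theta)$ of $f(x+W\theta)$;
- a linear subspace $S$ predicted to contain the gradients $\nabla f(x'+W\theta)$.

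The parameters $\theta$ at which the predictions may be wrong are called *defective*. A defective parameter can be used to *enlarge* the memory. Appendix B.1 gives the constructions, and Lemma 3.1 lists all that is used about them.

**Tests.** Given a chart with center $y$ and prediction $\tilde f_y$, the test of a vector $d$ builds charts at $y\pm d$. It *fails* if

$$\mathbb E\,\Pi_{[0,2\|d\|]}\big(\tilde f_{y+d}+\tilde f_{y-d}-2\tilde f_y\big)>2\Lambda\|d\|^2,\tag{4}$$

where $\Pi$ denotes projection.

**Gradient estimates.** Let $h:=1/(N\Lambda^2)$, and let $(e_l)$ be an orthonormal basis of the subspace $S$ of the same chart. At the current iterate $x$ we set

$$G:=\mathbb E\,\Pi_{B(\nabla f(x),\,4w(\theta))}\Big(\sum_l\frac{\tilde f_{y+he_l}(\theta)-\tilde f_y(\theta)}{h}\,e_l\Big).\tag{5}$$

The integrands in (4) and (5) are known functions, so the integrals cost no calls.

**Audits.** An audit makes $\lceil N\Lambda^4\rceil$ independent draws. Each draw picks a uniformly random chart of the current attempt and a parameter $\theta$ with density proportional to $w$, and checks whether $\theta$ is defective. If a test failed, the audit makes as many further draws for each of its three charts.

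> **Algorithm 1 (halving the gap in the normalized setting)**
>
> **Require:** $z$ with $\varphi(z)\le\min\varphi+1$.
>
> **Initialize:** empty probe, empty memory, $\alpha=1/(N\Lambda)$, $T=\lceil2/\alpha\rceil$.
>
> **Repeat** the following *attempt* at most $M+D$ times.
>
> 1. Set $x^0=u^0=z^\sharp$.
> 2. For $t=0,\dots,T-1$, leaving the loop at the first failed test:
>    - Build a chart at $(1-\alpha)x^t+\alpha u^t$ and call its center $y^t$.
>    - Test each $he_l$, and compute $G^t$ by (5).
>    - Set $u^{t+1}=\operatorname{prox}_{(N/4)g}\big(u^t-\tfrac N4G^t\big)$ and $d^t=\alpha(u^{t+1}-u^t)$.
>    - If $d^t\neq0$, test $\max\{1,h/\|d^t\|\}\,d^t$.
>    - Set $x^{t+1}=(1-\alpha)x^t+\alpha u^{t+1}$.
> 3. Audit. If a defective parameter is found, enlarge the memory and end the attempt.
> 4. If the test of a vector $d$ failed at step $t$, append $(x^t,y^t,d/\|d\|)$ to the probe. Otherwise **return** $x^T$.

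Since $\operatorname{dom}g\subseteq B(0,N)$, for large $N$ we have $\|y^t-x^t\|\le\frac12$, and every tested vector has length in $[h,1]\subseteq[N^{-2},1]$.

### 3.1 Preliminary lemmas

The memory is either *valid* or not, in a sense defined in Appendix B.1. The empty memory is valid.

**Lemma 3.1 (charts).** *As long as the memory is valid, the following hold almost surely.*

1. *A chart costs $O(1)$ calls, and $\dim S=O(1)$. One more call decides whether a given $\theta$ is defective.*
2. *For almost every nondefective $\theta$, we have $|\tilde f_x(\theta)-f(x'+W\theta)|\le\eta$, and $f$ is differentiable at $x'+W\theta$ with gradient in $S$.*
3. *From almost every defective $\theta$, the memory can be enlarged with $O(\log N)$ calls. It then stays valid with probability at least $1-1/N$. At most $D$ enlargements can leave it valid.*

Define the *defect* of a chart as $\mathbb E[w(\theta)\mathbf 1\{\theta\text{ is defective}\}]$. Call an attempt *reliable* if the mean defect of its charts is at most $1/(N\Lambda^3)$, and the same bound holds for each chart of a failed test.

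**Lemma 3.2 (main inequality).** *Let $N$ be large, the memory valid and the hypothesis of Lemma 2.3 satisfied. In a reliable attempt, every computed iterate obeys*

$$\Phi(x^t)-\min\varphi\le(1-\alpha)^t+\tfrac18+O(1/\Lambda).\tag{6}$$

*If the test of $d$ fails at step $t$, then $\mathcal D(y^t,d)>\Lambda\|d\|^2$.*

### 3.2 Convergence and rates

The main theorem uses the variation of the subgradients at a single scale, a quantity also studied by Diakonikolas and Guzmán (2024). Let $\omega(r)$ be the supremum of $\|\xi-\xi'\|$ over subgradients at points of $B(\bar x,2R)$ at distance at most $r$.

**Theorem 3.3 (upper bound).** *For all $D$ and $\delta\in(0,1]$ there is $N_0(D,\delta)$, independent of $n$, with the following property. Let A1 and A2 hold, and let $R,\varepsilon>0$ and an integer $N\ge N_0$ satisfy*

$$\tfrac RN\,\omega\big(\tfrac RN\big)\le\varepsilon.$$

*Then a randomized method with inputs $(D,\delta,R,\varepsilon,N)$ makes at most $N^{1+\delta}$ calls and, with probability at least $\frac12$, returns $x$ with*

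$$\varphi(x)\le\min_{B(\bar x,R)}\varphi+\varepsilon.$$

Under A4 one may take $\varepsilon=L(R/N)^{1+\nu}$. A weighted grid search, in the spirit of Roulet and d'Aspremont (2020), removes all five inputs.

**Corollary 3.4 (universality).** *There is one randomized method, given only $\bar x$, $g$ and the oracle, with the following property. Under Assumption 2.1, for all $\varepsilon>0$ and $\delta,\pi\in(0,1)$, its best point is $\varepsilon$-optimal with probability at least $1-\pi$ after*

$$C(D,\delta)\,\Big(1+\frac{LR^{1+\nu}}{\varepsilon}\Big)^{\frac1{1+\nu}+\delta}\Big(1+|\log R|+|\log\varepsilon|+\log\tfrac1\pi\Big)^6$$

*oracle calls.*

**Theorem 3.5 (lower bound).** *There is an absolute constant $c_0>0$ with the following property. Let $\nu\in[0,1]$, $L,R>0$, $K\ge1$ and $n=2K+10$. For every randomized method making at most $K$ calls, some instance satisfies Assumption 2.1 with $D=2$ and $g=0$, and the output $x$ obeys*

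$$f(x)-\min f\ge c_0L(R/K)^{1+\nu}$$

*with probability at least $\frac34$.*

Hence the optimal exponent is $1+\nu$ for every fixed $D\ge2$. For $\nu<1$, the constant in Corollary 3.4 cannot be uniform in $D$ when $\delta$ is small. For $\nu=0$ this is immediate, since the classical hard instance has degree of order $K$.

## 4 Examples

The degree does not increase under affine substitution (Fact A.1). The degree of a maximum is at most the sum of the degrees, as one sees by multiplying the polynomials. The degree of a sum is bounded in terms of the two degrees, by taking the resultant of $Q_1(x,s)$ and $Q_2(x,t-s)$ in $s$. The following functions therefore have bounded degree for matrices of any size. Each may be combined with an arbitrary $g$, such as an $\ell_1$ penalty.

- **Norms and their powers:** $\|Ax-b\|_2^p$ for fixed rational $p\ge1$, and $\|Ax-b\|_{2m}$ for fixed $m$. This includes the square-root Lasso.
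- **Power penalties:** a convex quadratic plus $\|Ax-b\|_2^p$. For $p=\frac32$ the black-box exponent improves from $\frac54$ to $\frac32$.
- **Exact penalties and robust objectives:** sums and maxima of a fixed number of convex polynomials of fixed degree and of terms $\|A_ix-b_i\|_2+\langle c_i,x\rangle$.

For these explicit formulas, smoothing can be done by hand when the formula is available. Theorem 3.3 needs neither the formula nor the existence of such a decomposition.

Losses such as $\|Ax-b\|_p^p$ with $1\le p<2$ have a degree that grows with the number of rows. Our bounds are not uniform over them.

## 5 Conclusions

For convex semialgebraic functions of fixed degree, the optimal dimension-free exponent is $1+\nu$ rather than $(1+3\nu)/2$. One black-box method attains it for all $\nu$, including the nonsmooth case.

The method establishes a complexity bound and is not meant for computation: its constants are very large, and its charts use exact algebraic interpolation. The results also do not improve the guarantee for the particular stepsize rule of Oikonomidis et al. (2024). It remains open whether the same exponent can be reached deterministically, with numerical stability, or with polynomial dependence on $D$.

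## A Proofs of Section 2.1

Put $q:=2D^2$. We use the Remez inequality of Brudnyi and Ganzburg (1973). If $p\ne0$ is a polynomial of degree at most $q$ and $u$ is uniform on a convex body $X\subset\mathbb R^k$, then

$$\mathbb P\big(|p(u)|\le s\sup\nolimits_X|p|\big)\le4k\,s^{1/q}.\tag{7}$$

### A.1 Algebraic functions

**Fact A.1.** *Let $\psi$ be continuous and of degree at most $D$.*

1. *Its composition with an affine map has degree at most $D$.*
2. *Its polynomial $Q$ can be chosen so that $\Delta:=\operatorname{Res}_t(Q,\partial_tQ)$ is nonzero and of degree at most $q$. Off $\{\Delta=0\}$, the function $\psi$ is analytic, and on its graph $\partial_tQ\ne0$ and $\nabla_xQ=-\partial_tQ\,\nabla\psi$.*
3. *For real $u,e$, the function $s\mapsto\psi(u+se)$ extends holomorphically to every disc $|s|<\rho$ containing no complex zero of $\Delta(u+se)$.*

*Proof.* For 1, let the map be $u\mapsto z+Wu$. Choose $z_i\to z$ with $Q(z_i,\cdot)\not\equiv0$. Normalize the polynomials $Q(z_i+Wu,t)$ and take a limit point. It is nonzero and vanishes on the graph by continuity.

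For 2 and 3, take $Q$ squarefree. By Gauss's lemma it is squarefree in $\mathbb R(x)[t]$, so $\Delta\neq0$. Wherever $\Delta(x)\ne0$, the polynomial $Q(x,\cdot)$ has full degree and simple roots. These roots are holomorphic on simply connected sets, and by continuity $\psi$ follows one of them. ∎

The next lemma is a Bernstein inequality of the type studied by Roytwarf and Yomdin (1997).

**Lemma A.2.** *Let $\chi$ be holomorphic on the unit disc, with $P(s,\chi(s))\equiv0$ for some polynomial $P\ne0$ of degree at most $D$. If $|\chi|\le1$ on $(-1,1)$, then $|\chi(s)|\le C(D)$ for $|s|\le\frac12$.*

*Proof.* Write $P=\sum_lc_l(s)t^l$. Choose a circle $|s|=r\in[\frac12,\frac34]$ at distance $\gtrsim1$ from the roots of all nonzero $c_l$. On this circle each $|c_l|$ varies by at most a factor $C_1(D)$. Let $m_l$ be its maximum.

Two nonzero numbers $m_lA^l$ and $m_{l'}A^{l'}$ are within a factor $(D+1)C_1$ of each other only when $\log A$ lies in an interval of bounded length. Some $A\in[2,C(D)]$ avoids all these intervals. One term of $P$ then dominates the sum of the others on $\{|s|=r,\ |t|=A\}$.

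So $|\chi|\neq A$ on the circle. Since $|\chi(r)|\le1$, we get $|\chi|<A$ there, and the maximum principle finishes the proof. ∎

### A.2 A counting lemma

In $\mathbb R^{3M}$ consider the slices

$$\Sigma_j:=\Theta_{j-1}\times\{(1,1,0)\}\times\{0\},$$

each with its uniform probability measure. The following lemma is modeled on triangular independence arguments such as that of Frankl (1982), and on the behavior of Hilbert functions under hyperplane sections. Determinants replace dimensions because vanishing is only approximate.

**Lemma A.3.** *Fix $q\ge2$, $\beta\in(0,1]$, $M\ge2$ and $C$, and let $N$ be large in terms of these. Let $J\subseteq\{2,\dots,M\}$ and $\mu\ge N^{-24q}$. For $j\in J$, let $p_j$ be a polynomial of degree at most $2q$ with coefficients bounded by $C$, and let $E_j\subseteq\Sigma_j$ have measure at least $N^{-3}$. Suppose that on each $E_j$*

$$|p_j|\ge N^\beta\mu,\qquad|p_i|\le\mu\quad(i\in J,\ i<j).$$

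*Then*

$$|J|\le J_0:=1+384\,q\,\beta^{-1}(1+24/\beta)^{2q}.$$

The point is that $J_0$ does not depend on $M$.

*Proof.* Implicit constants may depend on $q,\beta,M,C$ and on the degree $m$ below, but not on $N$.

Let $\mathcal P_{l,m}$ be the space of polynomials of degree at most $m$ in the first $l$ variables, with the monomials as orthonormal basis. For $I\subseteq J$ consider

$$\mathsf T:\ \mathcal P_{l,m}^I\to\mathcal P_{l,m+2q},\qquad(a_i)\mapsto\mu^{-1}\sum_{i\in I}a_i\,p_i(u_1,\dots,u_l,0).$$

Let $V(l,I,m)$ be the largest absolute value of a square minor of $\mathsf T$, the empty minor being $1$. By the Cauchy–Binet formula, $V^2\asymp\det(\mathrm{Id}+\mathsf T\mathsf T^\top)$.

*Step 1: adding a variable.* Order rows and columns by the exponent of $u_{l+1}$. The matrix for $l+1$ variables is then block triangular. Its diagonal blocks are the matrices for $l$ variables and degrees $m,m-1,\dots,0$. Choosing a largest minor in each block gives

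$$V(l+1,I,m)\ge\prod_{i=0}^mV(l,I,m-i).\tag{8}$$

*Step 2: interpolation nodes in $E_j$.* Let $r=3j-3$ and $\mathcal A=\{\gamma\in\mathbb N^r:|\gamma|\le m\}$. We find points $(u^{(\gamma)})_{\gamma\in\mathcal A}$ in $E_j$ whose Vandermonde determinant for $\mathcal P_{r,m}$ has absolute value $\gtrsim N^{-6\sum_{\mathcal A}\gamma_1}$.

A random variable $Y\in[0,1]$ with mean $p$ satisfies $\int_{p/2}^1\mathbb P(Y\ge\ell)\,d\ell\ge p/2$. Hence some $\ell\in(0,1]$ has

$$\ell\,\mathbb P(Y\ge\ell)\ge\frac{p}{2\ln(2/p)}.$$

Start from $E^{(r)}=E_j\subseteq[-c,c]^r$. For $i=r,\dots,1$, apply this fact to the relative lengths of the fibers of $E^{(i)}$ in its last coordinate. We obtain $\ell_i$ and the set $E^{(i-1)}$ of points whose fiber has relative length at least $\ell_i$. Each step loses a factor $O(\log N)$, so $\prod_i\ell_i\ge N^{-6}$.

Now choose numbers $a(\gamma_1,\dots,\gamma_i)$ recursively. In the fiber over the coordinates already chosen, take $m+1$ points, indexed by $\gamma_i=0,\dots,m$, at mutual distances $\gtrsim\ell_i$. Let $u^{(\gamma)}_i=a(\gamma_1,\dots,\gamma_i)$. The polynomials

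$$b_\gamma(u)=\prod_{i\le r}\ \prod_{l<\gamma_i}\big(u_i-a(\gamma_1,\dots,\gamma_{i-1},l)\big)$$

arise from the monomials by a change of basis of determinant one. Moreover $b_\gamma(u^{(\gamma')})=0$ when $\gamma'$ precedes $\gamma$ lexicographically, and $|b_\gamma(u^{(\gamma)})|\gtrsim\prod_i\ell_i^{\gamma_i}$. The sum $\sum_{\mathcal A}\gamma_i$ does not depend on $i$, so the claim follows.

*Step 3: adding a polynomial.* Let $j\in J$, $l=3j$ and $I=\{i\in J:i<j\}$. Put $H=\mathrm{Id}+\mathsf T\mathsf T^\top$, and let $\mathsf E:\mathcal P_{l,m+2q}\to\mathbb R^{\mathcal A}$ be evaluation at the nodes.

We have $\|\mathsf E\|\lesssim1$. We also have $\|\mathsf E\mathsf T\|\lesssim1$, because $|p_i|\le\mu$ on $E_j$. Thus $\|\mathsf EH^{1/2}\|\lesssim1$, that is, $\mathsf E^\top\mathsf E\preceq O(1)H^{-1}$.

Let $\mathsf T'$ be multiplication by $p_j(u_1,\dots,u_l,0)/\mu$ on $\mathcal P_{r,m}$. Then

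$$\frac{\det(H+\mathsf T'\mathsf T'^\top)}{\det H}=\det(\mathrm{Id}+\mathsf T'^\top H^{-1}\mathsf T')\gtrsim\det(\mathsf E\mathsf T')^2.$$

The matrix $\mathsf E\mathsf T'$ is the Vandermonde matrix with each row multiplied by a number of absolute value at least $N^\beta$. Hence

$$V(3j,I\cup\{j\},m)\gtrsim V(3j,I,m)\,N^{\sum_{\mathcal A}(\beta-6\gamma_1)}.\tag{9}$$

*Step 4: comparison.* Put $k=3M$. Induction on $l$, using (8) at each step and (9) whenever $l=3j$ with $j\in J$, gives

$$\log_NV(k,J,m)\ge|J|\sum_{\gamma\in\mathbb N^{k-3},\,|\gamma|\le m}(\beta-6\gamma_1)-o(1).$$

The mean of $\gamma_1$ in this sum is $m/(k-2)$. For $m=\lfloor\beta(k-2)/12\rfloor$ the sum is therefore at least $\frac\beta2\binom{k-3+m}{m}$.

On the other hand, the entries of $\mathsf T$ are $O(N^{24q})$, so

$$\log_NV(k,J,m)\le24q\binom{k+m+2q}{k}+o(1).$$

Finally, since $m\le k-2$ and $m+1\ge\beta k/24$,

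$$\binom{k+m+2q}{k}\le\Big(1+\frac{k}{m+1}\Big)^{2q}\binom{k+m}{m}\le8\Big(1+\frac{24}\beta\Big)^{2q}\binom{k-3+m}{m}.$$

Comparing the two bounds proves the lemma. ∎

### A.3 Proof of Theorem 2.2

Put $\beta=\delta/20$ and $\lambda=N^\beta$, so that $\Lambda=\lambda^4$. Choose an integer

$$M>1+J_0\Big(1+\frac2\beta\Big)\Big(1+\frac{11q+2}\beta\Big),\tag{10}$$

and suppose that (3) holds.

Let $\psi(u)=f(z+W_Mu)$. Let $\Delta$ be its polynomial from Fact A.1, scaled so that its largest coefficient has absolute value one. Let $e_j$ be the unit vector of coordinate $3j$, so that $W_Me_j=v_j$. Then (3) says that the mean over $\Sigma_j$ of

$$\psi(u+s_je_j)+\psi(u-s_je_j)-2\psi(u)\tag{11}$$

exceeds $\Lambda s_j^2\ge N^{-4}$.

*Step 1: a small translation.* Translating $u$ by any $\zeta\in[-N^{-7},N^{-7}]^{3M}$ changes (11) by $O(N^{-5})$. On the cube of this size around the center of any $\Sigma_j$, the supremum of $|\Delta|$ is $\gtrsim N^{-7q}$. By (7) and a union bound, one $\zeta$ makes $|\Delta|\gtrsim N^{-7q}$ at all $M$ translated centers.

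Replace $\psi$ and $\Delta$ by their translates. The means of (11) still exceed $\Lambda s_j^2/2$, and the coefficients of $\Delta$ are $O(1)$. By (7), on each $\Sigma_j$,

$$\mathbb P(|\Delta|<N^{-11q})\lesssim N^{-4}.\tag{12}$$

*Step 2: large curvature forces nearby zeros.* Let $\rho_i(u)$ be the smaller of $1$ and the least modulus of a complex zero of $s\mapsto\Delta(u+se_i)$. We claim that for $u\in\Sigma_j$ the quantity (11) is

$$\lesssim s_j^2/\max\{s_j,\rho_j(u)\}.$$

If $s_j>\rho_j/2$, this follows from (2). Otherwise consider

$$\chi(s)=\rho_j^{-1}\big(\psi(u+\rho_jse_j)-\psi(u)-\rho_js\,\partial_{e_j}\psi(u)\big).$$

By (1), $|\chi|\le1$ on $(-1,1)$. By Fact A.1 and Lemma A.2, $\chi$ is $O(1)$ on $|s|\le\frac12$. It has a double zero at the origin, so $|\chi(s)|\lesssim|s|^2$ there. Taking $s=\pm s_j/\rho_j$ proves the claim.

Consequently $\mathbb E[1/\max\{s_j,\rho_j\}]\gtrsim\lambda^4$. Split the values of this maximum into intervals $(\sigma/\lambda,\sigma]$, where $\sigma\in[N^{-2},1]$ is an integer power of $\lambda$. There are at most $1+2/\beta$ such intervals. One of them gives

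$$\mathbb P(\rho_j\le\sigma)\gtrsim\lambda^3\sigma.\tag{13}$$

In particular $\lambda^2\sigma<1$ for large $N$.

*Step 3: zeros are rarely near in earlier directions.* For $i<j$, coordinate $3i$ is uniform on $[-c,c]$ in $\Sigma_j$. On almost every line in this direction, $\Delta$ has at most $q$ complex zeros. Hence

$$\mathbb P(\rho_i\le\lambda^2\sigma)\lesssim\lambda^2\sigma.$$

Remove these events and the event in (12) from the event in (13). What remains has measure at least $N^{-2}$. Split it according to the size of $|\Delta|$. We obtain a set $E_j\subseteq\Sigma_j$ of measure at least $N^{-3}$ and an integer power $\tau\in[N^{-11q-1},N]$ of $\lambda$ such that, on $E_j$,

$$\tau\le|\Delta|<\lambda\tau,\qquad\rho_j\le\sigma,\qquad\rho_i>\lambda^2\sigma\quad(i<j).$$

*Step 4: counting.* By (10), more than $J_0$ indices $j\ge2$ share the same pair $(\sigma,\tau)$. Call this set $J$, and define

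$$p_i(u)=\sum_{l=1}^q\Big(\frac{\sigma^l}{l!}\,\partial_{e_i}^l\Delta(u)\Big)^2.$$

This is the sum of the squares of the nonconstant coefficients of $s\mapsto\Delta(u+\sigma se_i)$. It has degree at most $2q$ and coefficients $O(1)$.

Let $u\in E_j$. For $i=j$, the univariate polynomial has a zero in the closed unit disc. By Cauchy–Schwarz, $p_j(u)\ge\Delta(u)^2/q\ge\tau^2/q$.

For $i<j$, all its zeros have modulus above $\lambda^2$. Factoring it gives $p_i(u)\lesssim\Delta(u)^2\lambda^{-4}\le\tau^2\lambda^{-2}$.

For large $N$, Lemma A.3 therefore applies with $\mu=\tau^2/(q\lambda)\ge N^{-24q}$. It gives $|J|\le J_0$, a contradiction. ∎

### A.4 Proofs of Lemmas 2.3 and 2.4

*Proof of Lemma 2.3.* Jensen's inequality gives $\Phi\ge\varphi$.

Write $x^\sharp+W\theta=p+e$, where $p$ includes the columns $x_i-z$ and $e$ includes the others. The vector $e$ is centered, independent of $p$, and of norm at most $2Mc=\frac1{24}$. By (1),

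$$F(x^\sharp)\le\mathbb Ef(p)+\tfrac1{24}.$$

The point $p$ is a convex combination of $x$, with weight $\frac{23}{24}$, of the $x_i$, with weights $c+\theta_{3i-2}\in[0,2c]$, and of $z$. Its mean is $x^\sharp$. Convexity of $f$ and $g$ gives

$$\mathbb Ef(p)+g(x^\sharp)\le\tfrac{23}{24}\varphi(x)+\tfrac1{24}(\min\varphi+2)\le\varphi(x)+\tfrac1{12}.$$

Adding the two bounds proves the lemma. ∎

*Proof of Lemma 2.4.* The function

$$b(\theta)=f(x+W\theta)-f(x)-\langle\nabla f(x),W\theta\rangle$$

is convex and nonnegative, with mean at most $2$. The point $\theta'=(1-\frac1N)\theta$ is the center of a sub-box of $\Theta$ of relative volume $1/w(\theta)$. By Jensen's inequality, $b(\theta')\le2w(\theta)$.

Let $p=x+W\theta'$, $\xi\in\partial f(p)$ and $\|e\|=1$. By convexity and (1),

$$f(x)+\langle\nabla f(x),p-e-x\rangle\le f(p-e)\le f(p)-\langle\xi,e\rangle+1.$$

Hence $\|\xi-\nabla f(x)\|\le2w(\theta)+1$. Since $\|y+W\theta-p\|\le1$, one more use of (1) gives the bound $2w+2\le4w$. ∎

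## B Proofs of Section 3.1

### B.1 Construction of charts and proof of Lemma 3.1

Let $Q$ and $\Delta$ be the polynomials of Fact A.1 for $f$, and let $Z=\{\Delta=0\}$. They are used only in the analysis.

**The memory.** The memory consists of finitely many open balls and an affine subspace $U_0$ containing their centers. Initially there are no balls and $U_0=\{0\}$. The memory is *valid* if no ball meets $Z$.

For an affine subspace $U\supseteq U_0$, let $\mathcal G_U$ be the graph of $f$ over the part of $U$ lying in the balls. Let $P_U$ be a nonzero polynomial of least degree on $U\times\mathbb R$ that vanishes on $\mathcal G_U$. Let $S_U\subseteq\mathbb R^n$ be the span of the gradients of $f$ over the same part of $U$. With no balls, $P_U=1$ and $S_U=\{0\}$.

A valid memory has the following four properties.

*(a) $P_U$ divides every polynomial that vanishes on $\mathcal G_U$.*

For a single ball, these polynomials form a prime ideal, because $f$ is analytic on the ball. The ideal contains $Q|_{U\times\mathbb R}\ne0$, and hence an irreducible factor of it. It contains no polynomial coprime to that factor, since their resultant in $t$ would be nonzero and vanish on an open subset of $U$. So the factor generates the ideal. For several balls, the generator is the product of the distinct factors.

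In particular, $P_U$ divides $Q|_{U\times\mathbb R}$ and $\deg P_U\le D$. For $U\subseteq U'$, the restriction of $P_{U'}$ is a nonzero multiple of $P_U$.

*(b) If $y\in U\setminus Z$ and $P_U(y,f(y))=0$, then $\nabla f(y)\in S_U$.*

Let $v\perp S_U$. By Fact A.1, the polynomial $\langle v,\nabla_xQ\rangle$ vanishes on $\mathcal G_U$. By (a) it vanishes at $(y,f(y))$. Since $\partial_tQ\ne0$ there, $\langle v,\nabla f(y)\rangle=0$.

*(c) If $\dim U$ and the number of balls are $O(1)$, then $O(1)$ calls determine $P_U$ and $S_U$ almost surely, and $\dim S_U=O(1)$.*

On the part of $U$ in one ball, the functions $p(y,f(y))$ with $\deg p\le D$ form a space of analytic functions of dimension $O(1)$. Almost surely, each uniform sample lowers the dimension of the subspace vanishing at all samples, until that subspace is zero. This determines $P_U$.

The components of $\partial_tQ\,\nabla f$ belong to the same space. So a vector orthogonal to the sampled gradients is orthogonal to $S_U$.

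*(d) Suppose that $y\in U\cap B(0,\frac32N)$ is* novel, *meaning that $P_U(y,f(y))\neq0$. Then $O(1)$ calls enlarge the memory so that, with probability at least $1-1/N$, it stays valid and $\deg P_{U_0}$ increases.*

Draw $\zeta$ uniformly from the unit ball of $\mathbb R^n$, and replace $U_0$ by $U'=U+\mathbb R\zeta$. If $P_{U'}(y,f(y))=0$, then $P_{U'}$ restricts to a proper multiple of $P_U$, and we are done.

Otherwise choose $i\ge1$ such that, with $a=y+2^{-i}\zeta$,

$$P_{U'}(a,t)\ne0\quad\text{whenever }|t-f(y)|\le2N\cdot2^{-i}.$$

Add the ball with center $a$ and radius $2^{-i}r_i$, where $r_i\le1$ is specified next. If this ball misses $Z$, the new polynomial is a multiple of the old one and vanishes at $(a,f(a))$. Its degree is therefore larger.

To choose $r_i$, let $p_i(\zeta)=\Delta(y+2^{-i}\zeta)$. By equivalence of norms, its gradient on $B(0,2)$ is at most $C(n,q)\sup_{B(0,1)}|p_i|$. By (7), $\zeta$ lies within $r_i$ of a zero of $p_i$ with probability at most $4n(C(n,q)r_i)^{1/q}$. Choose $r_i$, depending only on $n,D,N,i$, to make this at most $2^{-i}/N$. A union bound over $i$ proves (d). The dimension $n$ affects these radii but not the number of calls.

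**Charts.** To build a chart at $x$, draw $x'$ uniformly from $B(x,\eta/(2N))$, and put $y_\theta=x'+W\theta$. Almost surely $x'\notin Z$, and then $y_\theta\notin Z$ for almost every $\theta$.

Let $U$ be the affine hull of $U_0$ and all the $y_\theta$. Compute $P_U$ and $S=S_U$, and form

$$\Gamma=\big\{(\theta,t)\in\Theta\times[0,5N^2]:\ P_U(y_\theta,t')\ne0\text{ whenever }|t'-t|\le\tfrac\eta{4D}\big\}.$$

We use a standard fact (Yomdin and Comte, 2004, Ch. 4, together with quantifier elimination). Suppose that a subset of a unit cube is defined by a first-order formula with a bounded number of variables and polynomials, all of bounded degree. Then it has a bounded number of connected components. Any two points of one component can be joined inside it by a path of bounded length. After rescaling, this applies to $\Gamma$.

Pick one point $(\theta,t)$ in each component and query $f(y_\theta)$. Label the component *upper* if $t\ge f(y_\theta)$, and *lower* otherwise. Set

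$$\tilde f_x(\theta)=\inf\{t:(\theta,t)\text{ lies in an upper component}\},$$

with value $0$ if there is no such $t$. Call $\theta$ *defective* if $y_\theta$ is novel or $|\tilde f_x(\theta)-f(y_\theta)|>\eta$.

Assertions 1 and 2 of Lemma 3.1 now follow from (b) and (c), provided the memory has bounded size.

**Enlargement.** Let $\theta$ be defective, with $y_\theta\notin Z$. If $y_\theta$ is novel, apply (d).

Otherwise, $P_U(y_\theta,\cdot)$ is nonzero by (a), so it has at most $D$ roots. Hence $(\theta,t_+)\in\Gamma$ for some $t_+\in(f(y_\theta),f(y_\theta)+\eta)$. There are two cases.

- The component of $(\theta,t_+)$ is lower, although this point is above the graph.
- That component is upper. Then $\tilde f_x(\theta)\le t_+$, so defectiveness forces $\tilde f_x(\theta)<f(y_\theta)-\eta$. Some upper component thus contains a known point below the graph.

In both cases we know two points of one component on opposite sides of the graph. Join them by a path of bounded length in the rescaled cube. Along it, $t-f(y_\theta)$ changes sign and is $O(N^2)$-Lipschitz. Bisection with $O(\log N)$ calls finds a point where its absolute value is at most $\eta/(4D)$. By the definition of $\Gamma$, the corresponding $y_\theta$ is novel, and (d) applies.

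Each enlargement that preserves validity increases $\deg P_{U_0}\le D$, so there are at most $D$ of them. A valid memory therefore has at most $D$ balls and satisfies $\dim U_0\le D(3M+2)$. This proves assertion 3 and the size bound used above. ∎

### B.2 Proof of Lemma 3.2

Let $p_t$ be the sum of the defects of the $O(1)$ charts built at step $t$. Reliability gives

$$\sum_tp_t\lesssim\frac{T}{N\Lambda^3}\lesssim\Lambda^{-2}.$$

*Tests.* Moving from the nominal point of a chart to its center changes $f$ by at most $\eta$. Off the defective parameters, each prediction in (4) is therefore accurate to $2\eta$. By (2), the left side of (4) differs from $\mathcal D(y^t,d)$ by at most

$$8\eta+2\|d\|\,p,\tag{14}$$

where $p$ is the sum of the three defects.

For a failed test, $p\le3/(N\Lambda^3)$ and $\|d\|\ge h$. Then (14) is smaller than $\Lambda\|d\|^2$ for large $N$, which proves the last assertion.

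Now consider a completed step, in which all tests passed. The function $s\mapsto\mathcal D(y^t,sd)$ is nondecreasing on $s\ge0$. Hence (14) gives

$$
\begin{aligned}
\mathcal D(y^t,he_l)&\le2\Lambda h^2+8\eta+2hp_t,\\
\mathcal D(y^t,d^t)&\le2\Lambda\|d^t\|^2+2\Lambda h^2+8\eta+2p_t.
\end{aligned}\tag{15}
$$

*Gradient error.* We prove (6) by induction. For large $N$, (6) implies

$$F(x^t)-f(x^t)\le\Phi(x^t)-\min\varphi\le2.$$

By Lemma 2.4, the ball in (5) then contains $\nabla f(y^t+W\theta)$.

Suppose that $\theta$ is nondefective for all charts of the step. This gradient then lies in $S$. By convexity, a forward difference quotient differs from the derivative by at most the second difference divided by $h$. The projection in (5) does not increase the error. For the remaining $\theta$, the error is at most $8w(\theta)$.

Put $\xi^t=\mathbb E\nabla f(y^t+W\theta)\in\partial F(y^t)$. By (15),

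$$\|G^t-\xi^t\|\le\sum_l\frac{\mathcal D(y^t,he_l)+4\eta}{h}+8p_t\lesssim\Lambda h+p_t.\tag{16}$$

*One step.* Let $\hat x=(x^\star)^\sharp$ for a minimizer $x^\star$ of $\varphi$, and let $a_t=\|u^t-\hat x\|^2\le4N^2$. The point $x^{t+1}$ is within $\eta/(2N)$ of $y^t+d^t$, and $F(y^t-d^t)\ge F(y^t)-\langle\xi^t,d^t\rangle$. Hence

$$
\begin{aligned}
F(x^{t+1})&\le F(y^t)+\langle\xi^t,x^{t+1}-y^t\rangle+\mathcal D(y^t,d^t)+2\eta\\
&\le(1-\alpha)F(x^t)+\alpha F(\hat x)+\alpha\langle\xi^t,u^{t+1}-\hat x\rangle+\mathcal D(y^t,d^t)+2\eta.
\end{aligned}
$$

The three-point inequality for the proximal step, multiplied by $\alpha$, reads

$$\alpha\big(\langle G^t,u^{t+1}-\hat x\rangle+g(u^{t+1})-g(\hat x)\big)\le\tfrac{2\alpha}N(a_t-a_{t+1})-2\Lambda\|d^t\|^2.$$

Combine these bounds with the convexity of $g$, with (15) and (16), and with $\alpha\|u^{t+1}-\hat x\|\le2/\Lambda$. We obtain

$$\Phi(x^{t+1})\le(1-\alpha)\Phi(x^t)+\alpha\Phi(\hat x)+\tfrac{2\alpha}N(a_t-a_{t+1})+O(h+p_t).$$

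*Summation.* Unroll this recursion. The weights increase with the step index and are at most one. Summation by parts therefore bounds the total contribution of the $a_t$ by

$$\tfrac{2\alpha}N\cdot4N^2=8/\Lambda.$$

The errors sum to $O(Th+\sum_tp_t)=O(1/\Lambda)$. By Lemma 2.3,

$$\Phi(x^0)\le\min\varphi+\tfrac98,\qquad\Phi(\hat x)\le\min\varphi+\tfrac18.$$

The first of these starts the induction. Together they give (6) at step $t+1$, with a constant independent of $t$. ∎

## C Proofs of Section 3.2

### Proof of Theorem 3.3

*One run of Algorithm 1.* If an attempt is not reliable, its audit finds no defective parameter with probability at most $\exp(-\Lambda/\mathbb Ew)\le1/N$. So, outside an event of probability $O(1/N)$, the memory stays valid and every attempt that passes its audit is reliable.

On this event, Lemma 3.2 shows inductively that every appended triple satisfies (3) and has $\varphi(x_i)\le\min\varphi+2$. By Theorem 2.2, at most $M-1$ triples are appended. By Lemma 3.1, there are at most $D$ enlargements. One of the $M+D$ attempts therefore returns a point. By (6), its gap is at most

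$$e^{-2}+\tfrac18+O(1/\Lambda)\le\tfrac12.$$

The run makes $O(N\Lambda^4)$ calls.

*Reduction to the normalized setting.* Make the following changes:

1. Translate $\bar x$ to the origin, and take $R/N$ as the unit of length.
2. Move the linearization of $f$ at $\bar x$ from $f$ to $g$.
3. Add the indicator of the ball to $g$.
4. Divide the objective by $\varepsilon$.

The degree bound is preserved, and (1) holds.

Since $0\le f\le N^2$ on $B(0,N)$, a minimizer of the new $g$ has gap at most $N^2$. While the current gap bound exceeds one, divide the objective by it and run Algorithm 1 afresh. The division preserves (1), and the run halves the bound.

After $O(\log N)$ runs the gap is at most one, which is $\varepsilon$ in the original units. The total failure probability is $O(N^{-1}\log N)$. The number of calls is $O(N^{1+4\delta/5}\log N)$, which is at most $N^{1+\delta}$ for large $N$.

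If an operation is undefined or this budget is exhausted, the method stops and returns $\bar x$. ∎

### Proof of Corollary 3.4

A *job* is indexed by positive integers $D',m,l,k$ and integers $i,j$. It is an independent run of the method of Theorem 3.3 with inputs $(D',1/m,2^i,2^j,2^l)$, followed by an evaluation of $\varphi$ at the output. The index $k$ only counts repetitions.

A job makes at most $2\cdot2^{l(1+1/m)}$ calls. Define its priority as this budget multiplied by

$$\big(D'\,m\,l\,k\,(1+|i|)(1+|j|)\big)^2.$$

Execute the jobs in increasing order of priority and keep the best point. The reciprocals of the displayed weights are summable. So all jobs of priority at most $X$ together make $O(X)$ calls.

Now take $D'=D$, $m=\lceil2/\delta\rceil$, $2^i\in[R,2R)$ and $2^j\in(\varepsilon/2,\varepsilon]$. Let $N=2^l\ge N_0(D,1/m)$ be minimal subject to $L(2^i/N)^{1+\nu}\le2^j$. Then

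$$N\lesssim(1+LR^{1+\nu}/\varepsilon)^{1/(1+\nu)}.$$

By A3, A4 and Theorem 3.3, one of the repetitions $k\le\lceil\log_2(1/\pi)\rceil$ succeeds with probability at least $1-\pi$. Since $l^2N^{1+1/m}\lesssim N^{1+\delta}$, their priorities obey the stated bound. ∎

### Proof of Theorem 3.5

For deterministic methods, the underlying residual bound is due to Nemirovski (1992). We handle randomization by Gaussian conditioning, as in Braverman et al. (2020).

Take $\bar x=0$ and $m=n-2=2K+8$. Let $A\in\mathbb R^{m\times n}$ have independent standard Gaussian entries, and let $b$ be a fixed unit vector. The hard function will be a fixed function of $\|Ax-\frac R{10}b\|$. Count the output as query $K+1$, and condition on the method's random seed.

*Revealed information.* Choose orthonormal vectors $v_1,v_2,\dots$ adaptively so that $V_k=\operatorname{span}(v_1,\dots,v_k)$ contains the first $k$ queries. Put $U_k=\mathbb Rb+AV_k$. Reveal $A$ on $V_k$ and $A^\top$ on $U_k$. This determines the first $k$ oracle answers.

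By induction and rotational invariance, the block of $A$ from $V_k^\perp$ to $U_k^\perp$ is conditionally standard Gaussian. In particular, the component $\gamma$ of $Av_{k+1}$ in $U_k^\perp$ is standard Gaussian in dimension $m-k-1$. Moreover,

$$A^\top\gamma=\|\gamma\|^2v_{k+1}+\|\gamma\|\gamma',$$

where $\gamma'$ is an independent standard Gaussian vector in $V_{k+1}^\perp$.

*A dual certificate.* Define

$$y_0=b,\qquad c_k=\langle A^\top y_k,v_{k+1}\rangle,\qquad y_{k+1}=y_k-c_k\gamma/\|\gamma\|^2.$$

Inductively, $y_k\in U_k$, $\langle y_k,b\rangle=1$ and $A^\top y_k\perp V_k$. Since $\mathbb E\|\gamma\|^{-2}=1/(m-k-3)$, the conditional expectations satisfy

$$
\begin{aligned}
\mathbb E_k\|A^\top y_{k+1}\|^2&=\|A^\top y_k\|^2+\frac{4c_k^2}{m-k-3},\\
\mathbb E_k\|y_{k+1}\|^2&=\|y_k\|^2+\frac{c_k^2}{m-k-3}.
\end{aligned}
$$

For $k\le K$ we have $c_k^2\le\|A^\top y_k\|^2$ and $m-k-3\ge K+5$. Therefore $\mathbb E\|A^\top y_k\|^2\le e^4n$, and $\mathbb E\|y_{K+1}\|^2\le1+e^4n$.

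The output lies in $V_{K+1}$, so

$$\big\|Ax-\tfrac R{10}b\big\|\ge\frac{R}{10\|y_{K+1}\|}.$$

*The instance.* The standard Gaussian estimates $\mathbb E\|A\|\le2\sqrt n$ and $\mathbb E\|A^\dagger b\|^2=1/(n-m-1)=1$ now apply. By Markov's inequality, there are absolute constants $C_1,c_1>0$ such that, with probability at least $\frac34$,

$$\|A\|\le C_1\sqrt n,\qquad\|A^\dagger b\|\le10,\qquad s(x):=\frac{\|Ax-\frac R{10}b\|}{C_1\sqrt n}\ge r:=\frac{c_1R}{n}$$

at the output $x$. Define

$$f=\tfrac12Lr^\nu\big(\sqrt{s^2+r^2}-r\big).$$

This function is convex and has degree at most two.

When the first two bounds hold, $f$ attains its minimum $0$ in $B(0,R)$. Its gradient is then bounded by $\frac12Lr^\nu$ and is $\frac12Lr^{\nu-1}$-Lipschitz, which implies A4. The third bound gives

$$f(x)\ge\tfrac{\sqrt2-1}2Lr^{1+\nu}.$$

Averaging over the seed and over $A$ yields one admissible matrix on which the method has this error with probability at least $\frac34$. Since $n\le12K$, the theorem follows. ∎
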